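# Collapse to point masses in the hyperbolic–parabolic chemotaxis system, and infinite fragmentation of a self-gravitating gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the three-dimensional hyperbolic–parabolic chemotaxis system can collapse to Dirac masses in finite time, before any shock forms. The number, positions and masses of the peaks are arbitrary. The result holds for every adiabatic exponent $1\le\gamma<4/3$, and the bound $4/3$ is sharp. It also holds for the gravitational Euler–Poisson system. For that system we further construct smooth solutions that fragment infinitely often: at the first singular time, a positive mass lies on a Cantor set of volume zero, without atoms.

## 1. Introduction

We study

$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho u)=0,\\
&(\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla(\rho^\gamma/\gamma)=\rho\nabla\phi-\beta\rho u,\\
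&\varepsilon\phi_t-\Delta\phi+b\phi=\rho-\rho_\infty,
\end{aligned}\tag{1.1}
$$

with constants $\gamma\ge1$, $\beta,b,\rho_\infty\ge0$ and $\varepsilon\in\{0,1\}$.

For $\varepsilon=1$ and $b>0$, this is the hyperbolic–parabolic chemotaxis (HPC) model of vasculogenesis [1, 2], with chemoattractant concentration $\phi+\rho_\infty/b$. If $\gamma\ne3/2$, a change of units reduces arbitrary positive coefficients to this form. For $\varepsilon=b=\beta=\rho_\infty=0$, it is the Euler–Poisson system of a gaseous star.

The HPC model is usually contrasted with the Keller–Segel model, whose solutions form Dirac peaks. Planar simulations [2, 3] show networks instead, and are read as showing shocks before any blow-up of the density [6]. This raises three questions. Can the density blow up? Must shocks come first? On what sets can mass concentrate?

### Previous results

For HPC, global solutions near stable constant states are known [4, 5]. The only singularity theorem I know is due to Lee [6]. He constructs one-dimensional solutions whose gradients blow up while the density stays bounded. For the planar isothermal model with $\varepsilon=b=0$, Chen, Huang and Liu [7] prove a conditional nonexistence theorem above mass $8\pi$ and suggest that Dirac masses form.

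More is known for the three-dimensional Euler–Poisson system.

- For $\gamma>4/3$, mass cannot concentrate [10].
- For $\gamma=4/3$, the Goldreich–Weber stars [8] contract to a point. They need a sufficiently large mass and have a vacuum boundary. Chen and Lin [9] recently obtained collapse of this type for white dwarfs.
- For $1<\gamma<4/3$, Guo, Hadžić and Jang [11] construct dust-like collapse, in which mass is absorbed continuously after the first singular time.
- For $1\le\gamma<4/3$, self-similar collapse is constructed in [12, 13]. Its radial stability for $\gamma=1$ is proved in [14].

All these collapsing solutions are radial and blow up at one point. For $\gamma<4/3$, that point carries no mass at the first singular time. The same holds for the smooth Euler implosions of [15].

### Results

Put $\alpha=(\gamma-1)/2$. Let $q(\rho)=\rho^\alpha/\alpha$ if $\gamma>1$. If $\gamma=1$, let $q(\rho)=\log\rho$ and assume $\rho_\infty>0$. A *smooth solution* is a $C^\infty$ solution on $[0,T)\times\mathbb R^3$ such that $\rho-\rho_\infty$, $q(\rho)-q(\rho_\infty)$, $u$ and $\nabla\phi$ belong to $C([0,T);H^k)$ for all $k$.

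**Theorem 1 (prescribed collapse).** *Let $1\le\gamma<4/3$. Choose distinct points $x_1,\dots,x_N\in\mathbb R^3$ and masses $M_i=\frac{4\pi}3R_i^3>0$. Choose $\rho_*\ge0$ and $u_*$ with*

$$\rho_*-\rho_\infty,\quad q(\rho_*)-q(\rho_\infty),\quad u_*\in C_c^\infty,\qquad \rho_*(x_i)>0 .$$

*Let $r_0>0$ be so small that the balls $B_i=\overline B(x_i,r_0)$ are disjoint and $\rho_*>0$ on them. Then there are $T>0$ and a smooth solution of (1.1), with $(b-\Delta)\phi(0)=\rho(0)-\rho_\infty$, that has the following properties as $t\uparrow T$.*

*(a) In the sense of measures,*

$$\rho(t)\rightharpoonup\sum_{i=1}^NM_i\delta_{x_i}+\rho_T,\qquad\text{where }\rho_T\in L^1_{\rm loc}\text{ and }\int_{B_i}\rho_T\le r_0+\int_{B_i}\rho_* .$$

*(b) Away from the points $x_i$, $(\rho,u)(t)$ converges in $C^\infty_{\rm loc}$. The limit equals $(\rho_*,u_*)$ outside $\bigcup B_i$.*

*(c) $(T-t)^2\|\rho(t)\|_{L^\infty}\to2/3$, and*

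$$(T-t)^2\rho\big(t,x_i+(T-t)^{2/3}y\big)\to\tfrac23\mathbf 1_{\{|y|\le(3/2)^{1/3}R_i\}}\quad\text{in }L^1_{\rm loc}.$$

*(d) If $\rho_*>0$ everywhere, then $\rho>0$ everywhere. If $\rho_\infty=0$, then $\rho(t)$ has compact support.*

For $\gamma>1$ and $\rho_\infty=0$, the total mass can therefore be arbitrarily small, and the collapsed fraction can be arbitrarily close to one.

**Theorem 2 (infinite fragmentation).** *In the setting of Theorem 1, let $N=1$ and $\varepsilon=b=0$. There is a smooth solution with $\rho(t)\rightharpoonup\mathfrak m+\rho_T$ as $t\uparrow T$. Here $\rho_T\in L^1_{\rm loc}$, and $\mathfrak m$ is a measure without atoms, of mass at least $M_1/2$, whose support is a Cantor set $\mathcal C$ of Lebesgue measure zero. The density is unbounded near every point of $\mathcal C$. Statement (b) holds away from $\mathcal C$, and (d) holds.*

This realizes hierarchical fragmentation, a scenario proposed by Hoyle [16], with infinitely many generations and $C^\infty$ data.

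The next proposition is a variant of the classical energy argument (compare [10]). For $\rho_\infty=0$, the energy

$$\int\Big(\tfrac12\rho|u|^2+\frac{\rho^\gamma}{\gamma(\gamma-1)}-\rho\phi+\tfrac12|\nabla\phi|^2+\tfrac b2\phi^2\Big)dx$$

is nonincreasing along smooth decaying solutions. For $\gamma=1$ its second term is $\rho\log\rho$.

**Proposition 3 (obstructions).** *Let $\rho_\infty=0$ and $D\le3$, with $b>0$ if $D<3$. Consider a solution on $[0,T)\times\mathbb R^D$ with finite mass $M$ and energy bounded above. If $\gamma=1$, assume that its second moment is bounded. Suppose that either*

*(i) $\int_{B(x,r)}\rho(t)\le Cr^s$ for all $t$, all $x$ and all $r\le1$, where $0\le s<D$ and $\gamma>2-\frac2{D-s}$; or*

*(ii) $D=3$, $\gamma=4/3$, and $M$ is below an absolute constant.*

*Then the densities $\rho(t)$ are uniformly integrable, so no mass concentrates.*

Case (i) with $s=0$ and case (ii) show that Theorem 1 fails for $\gamma\ge4/3$. They also show that it fails in dimensions one and two for every $\gamma>1$. Case (i) with $s=1$ rules out concentration onto a network of curves with bounded mass per unit length, for all $\gamma>1$ in space and all $\gamma\ge1$ in the plane.

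To my knowledge, Theorem 1 is the first proof of density blow-up for HPC. For Euler–Poisson with $1\le\gamma<4/3$, mass concentration at the first singular time, collapse at several points, and Theorem 2 also appear to be new.

No stability is claimed. Collapse for HPC in the two critical cases $(D,\gamma)=(2,1)$ and $(3,4/3)$ is not settled here, nor is Theorem 2 for $\varepsilon=1$.

### Method

We start from a pressureless free fall [18] in which a whole ball of particles reaches the center at once. The surrounding particles are delayed by an infinitely flat function. Because of this flatness, Lagrangian derivatives cost less than any power of $T-t$.

We correct this flow by a hierarchy of ordinary differential equations, an idea from [11]. We then solve away from the singular time and pass to a limit, as in Merle's multi-point construction [19].

The obstacle is that the heat equation runs in the opposite direction of time. It remembers earlier errors, so the remainder cannot be made to vanish to high order at $T$. We overcome this with a sharp energy estimate that needs no symmetry. It rests on the sum-of-squares identity (3.7).

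## 2. Reformulation

Assume $1\le\gamma<4/3$ until Section 9. Set

$$\kappa=\tfrac43-\gamma\in(0,\tfrac13],\qquad \tau=T-t,\qquad v=-u,\qquad j=\rho v,$$

$$c=\rho^\alpha,\qquad g=\nabla(-\Delta)^{-1}(\rho-\rho_\infty).$$

Let $\Gamma_s$ be the heat kernel, and let $K_s=-\int_s^\infty e^{-bs'}\nabla^2\Gamma_{s'}\,ds'$.

If $\varepsilon=1$, the function $\psi=\phi-(b-\Delta)^{-1}(\rho-\rho_\infty)$ vanishes at $t=0$ and solves $\psi_t+(b-\Delta)\psi=-(b-\Delta)^{-1}\operatorname{div}j$. For both values of $\varepsilon$ we thus have $\nabla\phi=g+\mathcal M[j,g]$, where

$$\mathcal M[j,g]=\varepsilon\mathcal Kj-\int_0^\infty be^{-bs}\,\Gamma_s*g\,ds,\qquad \mathcal Kj(\tau)=\int_0^{T-\tau}K_s*j(\tau+s)\,ds .$$

It suffices to solve, for $0<\tau\le T$,

$$\partial_\tau\rho+\operatorname{div}(\rho v)=0,\qquad \partial_\tau v+v\cdot\nabla v+c\nabla q=\beta v+g+\mathcal M[j,g].\tag{2.1}$$

Given a family of diffeomorphisms $x=X(\tau,a)$, we regard functions of $x$ as functions of the label $a$. A dot denotes $\partial_\tau$ at fixed $a$, and $\partial^I$ denotes derivatives in $a$. Put

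$$A=(\nabla_aX)^{-1},\qquad J=\det\nabla_aX,\qquad \Sigma=(\nabla_a\dot X)A,$$

so that $\nabla_x=A^T\nabla_a$. The $L^2$ norm $\|\cdot\|$ and the $H^k$ norms are taken in $a$. We write $L^2_x$ for the norm in $x$.

A label density $\bar n(a)$ defines a solution $\bar\rho=\bar n/J$, $\bar v=\dot X$ of the continuity equation. Bars denote the associated quantities. The residual in the velocity equation is

$$\mathcal R[X]=\ddot X+\bar c\nabla_x\bar q-\beta\dot X-\bar g-\mathcal M[\bar j,\bar g].$$

## 3. Collapsing flows

### The free fall

Fix $h>0$ with $\frac{4\pi}3\big((R_i+4h)^3-R_i^3\big)\le r_0$ for all $i$. Then fix $\Lambda$ with $\Lambda r_0>R_i+4h$ for all $i$. Put $a_i=\Lambda x_i$.

The *cores* are the balls $\overline B(a_i,R_i)$. Let $d(a)$ be the distance to their union, and let $V_i$ be the component of $V=\{d\le h\}$ containing $a_i$.

Fix a smooth nonincreasing function $\omega$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set $\chi=\omega(d/h)$ and $\chi_+=\omega(d/2h)$. Write $\chi=\sum\chi_i$, with $\chi_i$ supported around the $i$-th core.

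Let $\varphi$ be smooth and nondecreasing, with $\varphi(d)=e^{-1/d}$ for $0<d\le2h$ and $\varphi(d)=1$ for $d\ge4h$. Put $\lambda=(3/2)^{1/3}$, and fix $\sigma_0\in(0,\frac13)$ with $\lambda(3\sigma_0)^{2/3}\le1/\Lambda$. Define

$$\sigma=\sigma_0\varphi(d),\qquad\theta=\tau+\sigma .$$

The delay $\sigma$ vanishes exactly on the cores, and

$$|\partial^I\sigma|\le C_{I,\delta}\,\sigma^{1-\delta}\qquad\text{for all }I\text{ and all }\delta\in(0,1).\tag{3.1}$$

Set

$$\bar n=\chi_++(1-\chi_+)\Lambda^{-3}\rho_*(a/\Lambda),\qquad \mu_0=\chi_+\lambda\theta^{2/3}+(1-\chi_+)/\Lambda .$$

For $|a-a_i|\le R_i+4h$, define

$$X_0=x_i+\mu_0\,(a-a_i)-\tau(1-\chi_+)u_*(a/\Lambda).\tag{3.2}$$

Elsewhere let $X_0=a/\Lambda-\tau u_*(a/\Lambda)$.

For $\tau\le\sigma_0$, the factor $\mu_0$ is nondecreasing in $r=|a-a_i|$. The term containing $u_*$ is supported where $\mu_0$ is bounded below. Hence there is $T_0\le\sigma_0$ such that, for $0<\tau\le T_0$, the matrix $\nabla_aX_0$ is invertible everywhere, and uniformly so on $\{d\ge h\}$. On $\{d\le2h\}$ we have $\bar n=1$ and

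$$\ddot X_0=-\frac{a-a_i}{3\mu_0^2}.\tag{3.3}$$

### Symbol classes

All objects below are constructed on $0<\tau\le T$ for each $T\le T_0$, and **all constants are independent of $T$**. The letter $\delta$ denotes an arbitrarily small positive number. It may change from line to line, and constants may depend on it.

For functions smooth in $a$, with derivatives continuous in $\tau$, define

$$
\begin{aligned}
f\in S^m&\iff|\partial^If|\le C_{I,\delta}\,\theta^{m-\delta},\\
f\in\mathcal F^m&\iff|\partial^If|\le C_{I,\delta}\,\tau^{-1/3-\delta}\theta^{m-5/3},\\
f\in\mathcal E&\iff\|f(\tau)\|_{H^k}\le C_{k,\delta}\,\tau^{-1/3-\delta},
\end{aligned}
$$

for all $I$, $k$ and $\delta$. The classes $S^m$ and $\mathcal F^m$ shrink as $m$ increases. By (3.1), $\theta^m\in S^m$. Also,

$$S^mS^{m'}\subset S^{m+m'},\qquad S^m\mathcal F^{m'}\subset\mathcal F^{m+m'},\qquad S^{m-2}\subset\mathcal F^m.$$

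Elements of $\mathcal F^{5/3}$ supported in a fixed compact set belong to $\mathcal E$.

Call $X=X_0+\eta$ *admissible* if $\eta$ is supported in $V$, has the radial form $e(\tau,r)(a-a_i)$ on $V_i$, and satisfies

$$\eta\in S^{2/3+\kappa},\qquad\dot\eta\in S^{-1/3+\kappa},\qquad\ddot\eta\in\mathcal F^{2/3},\qquad|\nabla_a\eta|\le\tfrac12\mu_0 .\tag{3.4}$$

Write $\mu=\mu_0+e$. Since $e$ is an eigenvalue of $\nabla_a\eta$, we have $|e|\le\mu_0/2$.

Moreover, $\eta\in S^m$ implies $e\in S^m$. Away from $a_i$, divide by $r$. In the core, where $\theta=\tau$, use

$$e(a)=\int_0^1\xi^2(\operatorname{div}_a\eta)\big(a_i+\xi(a-a_i)\big)\,d\xi.$$

**Lemma 4.** *An admissible $X$ is a family of diffeomorphisms, with $J\ge\theta^2/C$ and*

$$
\begin{gathered}
\nabla_aX\in S^{2/3},\qquad A\in S^{-2/3},\qquad\dot X\in S^{-1/3},\qquad J^p\in S^{2p}\ \ (p\in\mathbb R),\\
\bar c\in S^{\kappa-1/3},\qquad\nabla_x\bar q\in S^{\kappa-1}.
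\end{gathered}\tag{3.5}
$$

*For $\zeta\in\mathbb R$ and $w,G\in\mathbb R^3$, the quadratic form*

$$Q(\zeta,w,G)=-\alpha(\operatorname{tr}\Sigma)\zeta^2-\Sigma w\cdot w+(1+\bar n)J^{-1/2}w\cdot G+\big(\Sigma-\tfrac12\operatorname{tr}\Sigma\big)G\cdot G$$

*satisfies*

$$Q\le\Big(\frac1{3\tau}+C\tau^{-1+\kappa/2}\Big)\big(\zeta^2+|w|^2+|G|^2\big).\tag{3.6}$$

*Proof.* On $\{d\ge h\}$, $\theta$ is bounded below and all these quantities have bounded derivatives. So it suffices to work on $\{d\le2h\}$. Put

$$z=\Big(1+\frac{2r\,\partial_r\sigma}{3\theta}\Big)^{-1}\in(0,1].$$

The symmetric matrix $\nabla_aX_0$ has radial eigenvalue $\mu_0/z$ and double tangential eigenvalue $\mu_0$. Hence $\nabla_aX\ge\mu_0/2$. Thus $X$ is a proper local diffeomorphism of $\mathbb R^3$, and so a diffeomorphism. The chain and Leibniz rules give (3.5), since $\bar c=\bar n^\alpha J^{-\alpha}$ and $-2\alpha=\kappa-\frac13$.

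By (3.4), $\Sigma$ and $J^{-1/2}$ differ from their values for $X_0$ by elements of $S^{\kappa-1}$. It therefore suffices to prove (3.6) for $X_0$.

For that flow, $\theta\Sigma$ has radial eigenvalue $z-\frac13$ and double tangential eigenvalue $\frac23$, and $J^{-1}=2z/(3\theta^2)$. Splitting vectors into radial and tangential parts, we find

$$
\begin{aligned}
\tfrac13(|w|^2+|G|^2)-\theta Q={}&\alpha(1+z)\zeta^2+\Big(\sqrt z\,w_r-\sqrt{\tfrac23}\,G_r\Big)^2+\Big|w_\perp-\sqrt{\tfrac{2z}3}\,G_\perp\Big|^2\\
&+\frac{1-z}2G_r^2+\frac{1-z}6|G_\perp|^2 .
\end{aligned}\tag{3.7}
$$

The right side is nonnegative, and $\theta\ge\tau$. ∎

## 4. Estimates for the chemical force

Define

$$\ell(\tau,x)=\tau^{2/3}+\min(1,|x-x_1|,\dots,|x-x_N|),\qquad[f]_k=\sum_{l\le k}\ell^l|\nabla_x^lf| .$$

For admissible $X$, the weight $\ell$ is comparable to $\theta^{2/3}$. By (3.5) and the chain rule,

$$[f]_k\le C\theta^{-\delta}\sum_{|I|\le k}|\partial^If|,\qquad\sum_{|I|\le k}|\partial^If|\le C\theta^{-\delta}[f]_k .\tag{4.1}$$

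**Lemma 5.** *Let $X$ be admissible.*

*(a) Put $N_k=\sup_{[\tau,T]}\big(\|\ell[j]_k\|_{L^2_x}+\|\ell[g]_k\|_{L^2_x}\big)$. For $k\ge3$ and $0<\nu\le1$,*

$$\|\mathcal M[j,g](\tau)\|_{H^k}\le\tau^{-1/3-\delta}\big(C_{k,\delta}\,\nu N_{k-1}+C_{k,\delta,\nu}N_{k-2}\big).$$

*(b) Suppose $j\in S^{m-3}$ is supported in $\operatorname{supp}\chi_i$, with $\frac23\le m\le\frac43$. Then $\chi_i\mathcal Kj\in\mathcal F^{m+1/3}$ and $(1-\chi_i)\mathcal Kj\in\mathcal E$.*

*Proof.* Let $\mathsf K_s$ denote $K_s$ or $\Gamma_s$. Its Fourier multiplier is bounded uniformly in $s$, and the Gaussian bounds give

$$|\nabla^l\mathsf K_s(y)|\le C_l(\sqrt s+|y|)^{-3-l}.$$

We freeze the weight $\ell$ at time $\tau$. This is allowed because $\ell(\tau,\cdot)\le\ell(\tau+s,\cdot)$.

For fixed $x$, split $f$ using the cutoff $\omega(4|\cdot-x|/\ell(x))$. On its support, $\ell$ is comparable to $\ell(x)$. In the far part, put all $l$ derivatives on the kernel. In the near part, put $l'$ of them on the kernel. For $l\ge1$ and $0\le l'\le l$, this gives

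$$\ell^l|\nabla^l\mathsf K_s*f|(x)\le C\,(k_s*|f|)(x)+C\int_{|y|\le\ell(x)/2}\frac{(\ell^{l'}[f]_{l-l'})(x-y)}{(\sqrt s+|y|)^{3+l'}}\,dy,\tag{4.2}$$

where $k_s(y)=(\sqrt s+|y|)^{-3}(1+|y|)^{-1}$. When $l'=0$, the right side is at most $Ck_s*[f]_l$.

(a) Take $p>3$ close to $3$. Then $\|\ell^{-1}\|_{L^p+L^\infty}\le C\tau^{-\delta}$. Convolution with $\mathsf K_s$ is bounded on $L^2$, and $\|k_s\|_{L^1}\le C\log(2+1/s)$. Both kernels have $L^{p_1}$ norm at most $Cs^{-\frac32(1-1/p_1)}$ for $p_1>1$. The Hölder and Young inequalities therefore give

$$\|\ell^{-1}\mathsf K_s*f\|_{L^2_x}+\|\ell^{-1}k_s*f\|_{L^2_x}\le C\tau^{-\delta}(1+s^{-3/p})\|\ell f\|_{L^2_x}.$$

Use (4.2) with $l'=0$ when $l=1$, and with $l'=1$ or $l'=2$ when $l\ge2$. Since $\ell\ge\tau^{2/3}$, we obtain

$$
\begin{aligned}
\|\ell^{-1}[\mathsf K_s*f]_k\|_{L^2_x}\le{}&C\tau^{-\delta}(1+s^{-3/p})\|\ell[f]_1\|_{L^2_x}\\
&+C\min\Big(\tau^{-2/3}s^{-1/2}\|\ell[f]_{k-1}\|_{L^2_x},\ s^{-1}\|\ell[f]_{k-2}\|_{L^2_x}\Big).
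\end{aligned}
$$

Integrate against $ds$ on $[0,T-\tau]$, or against $be^{-bs}ds$. Use the first entry of the minimum for $s<\nu^2\tau^{4/3}$ and the second otherwise. Finally, (4.1) and $J^{-1/2}\le C\tau^{-1/3}\ell^{-1}$ give

$$\|f\|_{H^k}\le C\tau^{-1/3-\delta}\|\ell^{-1}[f]_k\|_{L^2_x}.$$

This proves (a).

(b) Put $\ell_i=\tau^{2/3}+|x-x_i|$ and $p=4-\frac32m\in[2,3]$. At every time in $[\tau,T]$ we have $[j]_k\le C\tau^{-1/3-\delta}\ell_i^{-p}\mathbf 1_{B_i}$. Use (4.2) with $l'=0$ and integrate in $s$:

$$[\mathcal Kj]_k(x)\le C\tau^{-1/3-\delta}\int_{B_i}\min\big(|x-y|^{-1},|x-y|^{-3}\big)\ell_i(y)^{-p}\,dy .$$

The integral is at most $C\log(2/\tau)\min(1,\ell_i(x))^{2-p}(1+|x|)^{-3}$.

On $\operatorname{supp}\chi_i$, the factor $\ell_i^{2-p}$ is comparable to $\theta^{m-4/3}$. Off $V_i$ it is bounded. Both claims now follow from (4.1). ∎

## 5. An approximate solution

**Proposition 6.** *There is an admissible $X$ with $\mathcal R[X]\in\mathcal E$.*

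*Proof.* **Step 1: reduction to radial errors.** Define

$$\mathcal N[X]=\ddot\eta+\Big(\frac1{3\mu^2}-\frac1{3\mu_0^2}\Big)(a-a_i)+\chi_i\big(\bar c\nabla_x\bar q-\varepsilon\mathcal K(\chi_i\bar j)\big)$$

on $\operatorname{supp}\chi_i$, and $\mathcal N[X]=0$ elsewhere. This field is radial around each $a_i$, because $\mathcal K$ commutes with Euclidean motions. We claim that $\mathcal R[X]-\mathcal N[X]\in\mathcal E$.

Let $g_i=\nabla(-\Delta)^{-1}(\chi_i\bar\rho)$. By Newton's theorem, $g_i=-(a-a_i)/(3\mu^2)$ on $V_i$. By (3.3), this says

$$\ddot X_0-g_i=\Big(\frac1{3\mu^2}-\frac1{3\mu_0^2}\Big)(a-a_i)\quad\text{on }V_i.\tag{5.1}$$

Off $V_i$, Newton's theorem shows that $g_i$ and its derivatives are uniformly $O((1+|x|)^{-2})$. The same holds everywhere for the field of $(1-\chi)\bar\rho-\rho_\infty$, since this function is bounded in $C_c^\infty$.

The functions $(1-\chi)\ddot X_0$, $(1-\chi)\bar c\nabla_x\bar q$ and $(1-\chi)\bar j$ are also bounded in $C_c^\infty$, and $\beta\dot X\in\mathcal E$.

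Finally, $[\bar g]_k\le C\ell^{-2-\delta}(1+|x|)^{-2}$, so $\|\ell[\bar g]_k\|_{L^2_x}\le C$. Lemma 5(a) gives $\mathcal M[(1-\chi)\bar j,\bar g]\in\mathcal E$. This proves the claim.

It remains to achieve $\mathcal N[X]\in\mathcal F^{5/3}$. For any admissible flow, $\bar c\nabla_x\bar q\in S^{2\kappa-4/3}$ and $\bar j\in S^{-7/3}$. By Lemma 5(b), $\chi_i\mathcal K(\chi_i\bar j)\in\mathcal F^1$. In particular,

$$\mathcal N[X_0]\in\mathcal F^{2/3+\kappa}.$$

**Step 2: the correction.** Suppose $f=-\mathcal N[X]\in\mathcal F^m$ with $\frac23+\kappa\le m<\frac53$. At fixed $a$, set

$$\hat\eta=\tfrac35\theta^{4/3}\int_{\tau_*}^\tau\theta^{-1/3}f\,d\tau'-\tfrac35\theta^{-1/3}\int_0^\tau\theta^{4/3}f\,d\tau',$$

where $\tau_*=T$ if $m\le\frac43$, and $\tau_*=0$ otherwise. Then

$$\ddot{\hat\eta}-\frac4{9\theta^2}\hat\eta=f.$$

For small $\delta$, the integral of $s^{-1/3-\delta}(s+\sigma)^{p-2/3}$ is at most $C\theta^{p-\delta}$, when taken over $(0,\tau)$ if $p>0$ and over $(\tau,\infty)$ if $p\le0$. Apply this with $p=m-\frac43$ and $p=m+\frac13$. It gives

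$$\hat\eta\in S^m,\qquad\dot{\hat\eta}\in S^{m-1},\qquad\ddot{\hat\eta}\in\mathcal F^m.$$

Put $\eta'=\omega(\theta/\theta_*)\hat\eta$. The cutoffs are bounded in $S^0$ uniformly in $\theta_*$, so $|\nabla_a\eta'|\le C\theta_*^{\kappa/2}\theta^{2/3}$. Fix $\theta_*$, independently of $T$, so small that $\eta'$ is supported in $V$ and $|\nabla_a\eta'|\le\kappa\mu_0/4$.

The field $\eta'=e'(a-a_i)$ is radial, and it satisfies the three bounds just stated for $\hat\eta$. The cutoff errors are supported where $\theta\ge\theta_*$. Therefore

$$\ddot\eta'-\frac4{9\theta^2}\eta'+\mathcal N[X]\in\mathcal F^{5/3}.\tag{5.2}$$

We shall make at most $1/\kappa$ corrections. So all the flows $X_\xi=X+\xi\eta'$, $0\le\xi\le1$, are admissible, with uniform constants.

**Step 3: the new error.** The second term of $\mathcal N$ changes by

$$-\eta'\int_0^1\frac{2\,d\xi}{3(\mu+\xi e')^3}\ \in\ -\frac4{9\theta^2}\eta'+S^{m-2+\kappa}.$$

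On $\operatorname{supp}\chi$, the pressure term is $\bar c\nabla_x\bar q=-J^{-2\alpha}A^T\nabla_a\log J$. Along $X_\xi$ we have $\partial_\xi\log J=\operatorname{div}_x\eta'$ and $\partial_\xi A=-A\nabla_x\eta'$, where $\nabla_x\eta'\in S^{m-2/3}$. So this term changes by an element of $S^{m-2+2\kappa}$.

For the last term, let $j_\xi=\chi_i\dot X_\xi/J_\xi$. Its $\xi$-derivative at fixed $x$ is

$$j'_\xi=\partial_\xi j_\xi|_a-\eta'\cdot\nabla_xj_\xi\in S^{m-3}.$$

By Lemma 5(b),

$$\partial_\xi(\chi_i\mathcal Kj_\xi)|_a=\chi_i\mathcal Kj'_\xi+\eta'\cdot\nabla_x(\chi_i\mathcal Kj_\xi)\in\mathcal F^{\min(m+1/3,\,5/3)} .$$

With (5.2), this gives $\mathcal N[X+\eta']\in\mathcal F^{\min(m+\kappa,\,5/3)}$. We reach $\mathcal F^{5/3}$ after at most $1/\kappa$ steps. ∎

## 6. The energy estimate

Fix this $X$. We use $q$ to symmetrize the equations, as in [20], and look for a solution of the form

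$$q=\bar q+\zeta,\qquad v=\bar v+w,\qquad\rho=(\bar n+n)/J,\qquad g=\bar g+\tilde g .$$

No symmetry is imposed on the perturbation. For a given force $F$, consider

$$
\begin{aligned}
&\dot\zeta+w\cdot\nabla_x\zeta+(\bar c+\alpha\zeta)\operatorname{div}_xw+w\cdot\nabla_x\bar q+\alpha(\operatorname{tr}\Sigma)\zeta=0,\\
&\dot w+w\cdot\nabla_xw+(\bar c+\alpha\zeta)\nabla_x\zeta+\alpha\zeta\nabla_x\bar q+\Sigma w=\beta w+\tilde g+F,\\
&\dot n+\operatorname{div}_a\big((\bar n+n)Aw\big)=0,\\
&\tilde g=\nabla_x\Phi,\qquad-\operatorname{div}_a(\mathsf B\nabla_a\Phi)=n,\qquad\mathsf B=JAA^T .
\end{aligned}\tag{6.1}
$$

We prescribe zero data at a time $\tau_1\in(0,T)$.

The third equation is the continuity equation, so $\rho\ge0$. The functions $q(\rho)$ and $\bar q+\zeta$ solve the same ordinary differential equation along the flow of $v$, with the same data, so they agree. Thus (6.1) gives a solution of (2.1) when $F=F'$, where

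$$F':=-\mathcal R[X]+\mathcal M[\tilde j,\tilde g],\qquad\tilde j=J^{-1}(\bar n+n)w-(\operatorname{div}_x\tilde g)\bar v .\tag{6.2}$$

**Proposition 7.** *There are $T_1>0$ and constants $C_k$ with the following property. Let $0<\tau_1<T\le T_1$ and $1=L_3\le L_4\le\cdots$. Suppose that*

$$\|F(\tau)\|_{H^k}\le L_k\tau^{-2/5}\qquad\text{for all }k\ge3\text{ and a.e. }\tau.\tag{6.3}$$

*Then (6.1) has a unique solution on $[\tau_1,T]$, and for $k\ge3$,*

$$\|(\zeta,w)\|_{H^k}+\|n\|_{H^{k-1}}+\sum_{|I|\le k}\|J^{1/2}\partial^I\tilde g\|\le C_kL_k\tau^{1/2}.\tag{6.4}$$

*The only properties of $X$ used are the conclusions of Lemma 4.*

*Proof.* **Step 1: the energy.** Let $\Phi_I\in\dot H^1$ solve $-\operatorname{div}_a(\mathsf B\nabla_a\Phi_I)=\partial^In$. Put

$$G_I=J^{1/2}\nabla_x\Phi_I,\qquad U=(\zeta,w),\qquad E_k^2=\sum_{|I|\le k}\big(\|\partial^IU\|^2+\|G_I\|^2\big),\qquad E_{-1}=0.$$

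The difference $\Psi=\partial^I\Phi-\Phi_I$ solves

$$-\operatorname{div}_a(\mathsf B\nabla_a\Psi)=\operatorname{div}_a([\partial^I,\mathsf B]\nabla_a\Phi).$$

Test this equation with $\Psi$. By Lemma 4, for any function $f$,

$$|(\partial^{I'}\mathsf B)\nabla_af\cdot\nabla_a\Psi|\le C\tau^{-\delta}J|\nabla_xf||\nabla_x\Psi|,\qquad|(\partial^{I'}A^T)\nabla_af|\le C\tau^{-\delta}|\nabla_xf| .$$

Induction on $|I|$ gives the first bound below. The second follows from it and from $n=-J\operatorname{div}_x\tilde g$:

$$\|J^{1/2}\partial^I\tilde g-G_I\|\le C\tau^{-\delta}E_{|I|-1},\qquad\|n\|_{H^{k-1}}\le C\tau^{-\delta}E_k .\tag{6.5}$$

For $\tau\ge\tau_1$, the coefficients of (6.1) have bounded derivatives in $a$. The system for $U$ is symmetric hyperbolic. The equation for $n$ is a linear transport equation, and $n\mapsto\tilde g$ is bounded from $H^{k-1}\cap\dot H^{-1}$ to $H^k$. The classical iteration [21, Ch. 2] therefore gives a unique local solution, which continues while the $E_k$ stay bounded.

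We work under the bootstrap assumption $E_3\le\tau^{1/2}$. It implies

$$\|U\|_{W^{1,\infty}}+\|n\|_{L^\infty}\le C\tau^{1/2-\delta}.\tag{6.6}$$

**Step 2: the hyperbolic part.** Let $|I|\le k$. Apply $\partial^I$ to the first two equations and pair with $\partial^IU$.

The first-order terms have the form $\sum_l(\mathsf A^0_l+\mathsf A^1_l(U))\partial_{a_l}U$, with symmetric matrices. Here $\mathsf A^0_l\in S^{\kappa-1}$, and $\mathsf A_l^1$ is linear in $U$ with coefficients in $S^{-2/3}$. Integration by parts and Moser's commutator inequality bound their contribution by

$$C\big(\tau^{\kappa-1-\delta}+\tau^{-2/3-\delta}\|U\|_{W^{1,\infty}}\big)E_k^2.$$

The terms containing $\nabla_x\bar q$ or $\beta$ obey the same bound.

The commutators with $\Sigma\in S^{-1}$ contribute at most $C\tau^{-1-\delta}E_{k-1}E_k$. By (6.5) and $J^{-1/2}\le C/\tau$, so does replacing $\partial^I\tilde g$ by $J^{-1/2}G_I$.

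Set

$$\mathrm{Err}=\tau^{-1+\kappa/2}E_k^2+\tau^{-1-\delta}E_{k-1}E_k+\|F\|_{H^k}E_k.$$

We have shown

$$\frac12\frac d{d\tau}\|\partial^IU\|^2=\int\Big(-\alpha(\operatorname{tr}\Sigma)|\partial^I\zeta|^2-\Sigma\partial^Iw\cdot\partial^Iw+J^{-1/2}\partial^Iw\cdot G_I\Big)da+O(\mathrm{Err}).\tag{6.7}$$

**Step 3: the field.** We have $\dot{\mathsf B}=JA(\operatorname{tr}\Sigma-\Sigma-\Sigma^T)A^T$. Differentiating the weak form of the equation for $\Phi_I$ gives

$$
\begin{aligned}
\frac12\frac d{d\tau}\|G_I\|^2&=\langle\partial^I\dot n,\Phi_I\rangle-\frac12\int\dot{\mathsf B}\nabla_a\Phi_I\cdot\nabla_a\Phi_I\,da\\
&=\int J^{-1/2}(\nabla_aX)\,\partial^I\big((\bar n+n)Aw\big)\cdot G_I\,da+\int\big(\Sigma-\tfrac12\operatorname{tr}\Sigma\big)G_I\cdot G_I\,da .
\end{aligned}\tag{6.8}
$$

Expand the first integral, noting that $(\nabla_aX)\partial^{I'}A\in S^0$. Its main term is $\int\bar nJ^{-1/2}\partial^Iw\cdot G_I\,da$. The other terms containing $\bar n$ are bounded by $C\tau^{-1-\delta}E_{k-1}E_k$.

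The term containing $\partial^In=-J\Delta_x\Phi_I$ equals

$$-\int\Delta_x\Phi_I\;w\cdot\nabla_x\Phi_I\,dx=\int\big(\nabla_xw-\tfrac12\operatorname{div}_xw\big)G_I\cdot G_I\,da .$$

By (6.6), it is $O(\mathrm{Err})$.

The remaining terms have at most $k-1$ derivatives on $n$. Moser's product inequality bounds them by

$$C\tau^{-1-\delta}\big(\|n\|_{L^\infty}\|w\|_{H^k}+\|n\|_{H^{k-1}}\|w\|_{W^{1,\infty}}\big)E_k\le C\tau^{-1/2-\delta}E_k^2 .$$

**Step 4: conclusion.** The main terms in (6.7) and (6.8) add up to $\int Q(\partial^I\zeta,\partial^Iw,G_I)\,da$. By (3.6), for every $k\ge0$,

$$\dot E_k\le\Big(\frac1{3\tau}+C\tau^{-1+\kappa/2}\Big)E_k+C\tau^{-1-\delta}E_{k-1}+C\|F\|_{H^k}.$$

Put $L_0=L_1=L_2=1$. Gronwall's inequality gives

$$E_k(\tau)\le C\int_{\tau_1}^\tau\Big(\frac\tau s\Big)^{1/3}\big(s^{-1-\delta}E_{k-1}(s)+L_ks^{-2/5}\big)\,ds .$$

Since $\frac35>\frac13$, induction on $k$ yields $E_k\le C_{k,\delta}L_k\tau^{3/5-\delta}$.

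For small $T_1$, this gives $E_3\le\frac12\tau^{1/2}$, which closes the bootstrap. With (6.5), it also gives (6.4). ∎

## 7. Proof of Theorem 1

**The fixed point.** Let $\mathcal B$ be the set of forces on $[\tau_1,T]$ that satisfy (6.3). It is convex, and it is compact and metrizable in the weak topology of $L^2((\tau_1,T)\times\mathbb R^3)$.

For $F\in\mathcal B$, solve (6.1) and define $F'$ by (6.2). By (3.5), (4.1), (6.4) and the product inequality,

$$\|\ell[\tilde j]_{k-1}\|_{L^2_x}+\|\ell[\tilde g]_{k-1}\|_{L^2_x}\le C_kL_k\,\tau^{-1/3-\delta}\tau^{1/2}\le C_kL_k\qquad(k\ge3).$$

Here we used that $\ell J^{-1/2}$ and $\ell|A||\bar v|$ are $O(\theta^{-1/3-\delta})$.

Apply Proposition 6 and Lemma 5(a) with $\delta=1/30$. This gives

$$\tau^{2/5}\|F'\|_{H^3}\le CT^{1/30},\qquad\tau^{2/5}\|F'\|_{H^k}\le C_k+C_k\nu L_k+C_{k,\nu}L_{k-1}\quad(k\ge4).$$

The constants do not depend on $T$, $\tau_1$ or the $L_k$.

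Fix $T\le T_1$ with $CT^{1/30}\le1$. Then, successively for $k=4,5,\dots$, choose $\nu$ with $C_k\nu\le\frac12$ and take

$$L_k=L_{k-1}+2(C_k+C_{k,\nu}L_{k-1}).$$

With these choices, $F\mapsto F'$ maps $\mathcal B$ into itself.

This map is weakly continuous. Indeed, let $F_l\rightharpoonup F$. The corresponding solutions are bounded in $\mathrm{Lip}([\tau_1,T];H^k)$ for all $k$. So a subsequence converges weakly, and locally uniformly with all spatial derivatives. The limit solves (6.1) with force $F$, and by uniqueness the whole sequence converges. Since $\mathcal M$ is linear and bounded on space-time $L^2$, we get $F_l'\rightharpoonup F'$.

The Schauder–Tychonoff theorem gives a fixed point, and hence a solution of (2.1) on $[\tau_1,T]$.

Now let $\tau_1\to0$. The bounds (6.4) are uniform in $\tau_1$, and $\mathcal M$ at time $\tau$ involves only times in $[\tau,T]$. The same compactness argument and a diagonal subsequence give a solution of (2.1) on $(0,T]$ satisfying (6.4).

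Define $\phi$ by the third equation of (1.1), with the stated initial datum. By Section 2 we obtain a solution of (1.1). Smoothness in time follows from the equations.

**Behavior at the singular time.** Since $\dot X\in S^{-1/3}$, $X(\tau,\cdot)$ converges uniformly with all derivatives as $\tau\to0$.

The limit maps the $i$-th core to $x_i$. It is radial on $B(a_i,\Lambda r_0)$, with positive radial derivative off the core, and it equals $a/\Lambda$ outside these balls. So it maps the complement of the cores diffeomorphically onto $\mathbb R^3\setminus\{x_1,\dots,x_N\}$.

The measure $\rho\,dx$ is the image of $(\bar n+n)\,da$ under $X$. Moreover, $n$ and $w$ tend to zero in every $H^k$. The $i$-th core has volume $M_i$, and $\bar n=1$ on it. Together with the choice of $h$, this proves (a).

On compact sets off the cores, $\ddot X$ and its $a$-derivatives are integrable in $\tau$, by (3.4). So $\dot X$ converges there too. This proves (b).

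On $V$, the proof of Lemma 4 gives

$$\rho=(1+n)\,\frac{2z}{3\theta^2}\,\big(1+O(\theta^{\kappa/2})\big),$$

and $\rho$ is bounded elsewhere. On the $i$-th core we have $z=1$, $\theta=\tau$ and $X=x_i+\lambda\tau^{2/3}(1+o(1))(a-a_i)$. Labels outside the core with $|X-x_i|\le C\tau^{2/3}$ satisfy $0<\sigma\le C'\tau$, so their mass tends to zero. This proves (c).

Finally, $\|Aw\|_{C^1}\le C\tau^{-1/6-\delta}$ is integrable. So the flow of $Aw$ extends to $\tau=0$, and $\bar n+n$ is the push-forward of $\bar n$ under it. This proves (d). ∎

## 8. Proof of Theorem 2

We place smaller collapsing balls inside the core, and repeat this indefinitely. The underlying fact is that a spherical region of a homogeneous gravitating medium can be rearranged radially without disturbing the rest, as in the model of Einstein and Straus [17].

**The hierarchy.** The core is the only ball of generation $0$. Its *collar* is the closure of $\{0<d\le2h\}$.

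Inside the interior of each ball of generation $p-1$, use Vitali's covering theorem to choose finitely many disjoint closed balls. Take them of radius at most $2^{-p}$, filling at least the fraction $1-4^{-p}$ of its volume. These are the balls $P=\overline B(a_P,R_P)$ of generation $p$.

Enlarge each by a factor in $(1,2]$, keeping the enlarged balls disjoint and inside the interior of the parent. The collar of $P$ is the closed shell between $P$ and its enlargement.

Let $\Omega_p$ be the union of the balls of generation $p$, and let $\Omega=\bigcap_p\Omega_p$. Then $\Omega$ is a Cantor set that occupies at least half the volume of each ball $P$.

Let $\varphi_0=\varphi(d)$. For $p\ge1$, choose a smooth $\varphi_p$ that vanishes exactly on $\Omega_p$, equals $1$ outside the enlarged balls, and is radial and nondecreasing on their collars. Take it equal to $e^{-1/\operatorname{dist}(a,\Omega_p)}$ near $\Omega_p$. Then choose $0<\sigma_p\le2^{-p}\sigma_0$ so small that

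$$|\partial^I(\sigma_p\varphi_p)|\le2^{-p}(\sigma_p\varphi_p)^{1-1/p}\qquad(1\le|I|\le p).$$

The new delay $\sigma=\sum_{p\ge0}\sigma_p\varphi_p$ is smooth, vanishes exactly on $\Omega$, and satisfies (3.1). We define $\theta=\tau+\sigma$ and the symbol classes with this delay.

**The flow.** Put

$$\theta_p=\theta+\sum_{p'>p}\sigma_{p'}(1-\varphi_{p'}).$$

This function is independent of $a$ on $\Omega_p$, and is positive even at $\tau=0$.

Let $Y_0$ be the flow (3.2) with $\theta_0$ in place of $\theta$. On the enlargement of a ball $P$ of generation $p\ge1$, define

$$Y_p=Y_{p-1}+\lambda\big(\theta_p^{2/3}-\theta_{p-1}^{2/3}\big)(a-a_P)=y_P(\tau)+\lambda\theta_p^{2/3}(a-a_P),$$

where $y_P(\tau)=Y_{p-1}(\tau,a_P)$. Elsewhere let $Y_p=Y_{p-1}$.

For $\tau>0$, the flows $Y_p$ converge with all derivatives. Call the limit $X_0$. Near every point of $\{d<2h\}\setminus\Omega$, there is a ball $P$ such that

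$$X_0=y_P(\tau)+\mu_0\,(a-a_P),\qquad\mu_0=\lambda\theta^{2/3},\tag{8.1}$$

with $\sigma$ radial and nondecreasing about $a_P$.

Now call $X=X_0+\eta$ admissible if (3.4) holds, $\eta$ vanishes outside $V$ and off the collars, and $\eta=e\,(a-a_P)$ is radial on each collar.

For $m>0$, it is still true that $\eta\in S^m$ implies $e\in S^m$. Indeed, $\eta$ vanishes to infinite order at the inner edge of each collar, and $\theta$ increases outward. Taylor's formula gives $|\partial^I\eta|\le C_{I,k,\delta}R_P^k\theta^{m-\delta}$ on the collar, for every $k$. This absorbs the negative powers of $R_P$ caused by dividing by $|a-a_P|$.

By (8.1), the computations in Lemma 4 apply off $\Omega$, with uniform constants. The bounds extend to $\Omega$ by continuity, since $\Omega$ is nowhere dense. The bound for $\dot X$ follows from the bound for $\nabla_a\dot X$, because $\dot X$ has compact support. Thus Lemma 4 holds.

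**The gravitational field.** We claim that (5.1) holds on $V$, with $a_P$ in place of $a_i$ on each collar, and with right side zero off the collars.

Let $Z_p$ be $Y_p$ plus the part of $\eta$ supported in collars of generation at most $p$. We first prove the corresponding identity for $Z_p$, by induction. For $p=0$ it is Newton's theorem.

Let $P$ have generation $p$. The flow $Z_{p-1}$ maps the enlargement of $P$ to a ball of uniform density. By the induction hypothesis, the field $g_1$ in that ball is

$$\ddot Y_{p-1}=\ddot y_P-\frac{a-a_P}{3\lambda^2\theta_{p-1}^{4/3}}.$$

The second term is the ball's own field. So the mass outside the ball produces the constant field $\ddot y_P$ inside it.

Passing to $Z_p$ rearranges this ball radially. The field outside it is unchanged. Inside, the field becomes $\ddot y_P-(a-a_P)/(3\mu^2)$, where $Z_p=y_P+\mu\,(a-a_P)$. This is the identity for $Z_p$.

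For fixed $\tau>0$, the densities of the flows $Z_p$ are uniformly bounded and converge weakly. Their fields therefore converge uniformly, which proves the claim.

**The solution.** Since $\varepsilon=b=0$, we have $\mathcal M=0$, and Lemma 5 is not needed. On $\operatorname{supp}\chi$, the pressure term is radial on each collar and vanishes off the collars. The correction in Step 2 of Proposition 6 is computed at fixed $a$, so it preserves both properties. The proof of Proposition 6 thus gives an admissible $X$ with $\mathcal R[X]\in\mathcal E$.

For small $T$, the force $F=-\mathcal R[X]$ satisfies (6.3) with suitable $L_k$. Apply Proposition 7 and let $\tau_1\to0$, as in Section 7. We obtain a smooth solution whose density converges to the image of $\bar n\,da$ under $X(0,\cdot)$.

Each $Z_p(0,\cdot)$ is a diffeomorphism, because $\theta_p>0$. The map $X(0,\cdot)$ agrees with it off $\Omega_p$, and sends each ball of generation $p$ into its image under $Z_p(0,\cdot)$. Since the radii tend to zero, $X(0,\cdot)$ is injective.

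Hence $\mathcal C=X(0,\Omega)$ is a Cantor set. It has measure zero, because $J(0,\cdot)=0$ on $\Omega$. The image $\mathfrak m$ of $\mathbf 1_\Omega\,da$ has no atoms, has support $\mathcal C$, and has mass $|\Omega|\ge M_1/2$.

Off $\Omega$, the map $X(0,\cdot)$ is a local diffeomorphism. So the remaining mass has a density $\rho_T$, and (b) and (d) follow as before. Finally, $\tau^2\rho\to2/3$ along every trajectory $X(\tau,a)$ with $a\in\Omega$. ∎

## 9. Proof of Proposition 3

Completing the square in $\phi$ shows that the internal energy is at most $C+\frac12W$, where

$$W=\int\rho\,(b-\Delta)^{-1}\rho\,dx=\int_0^\infty e^{-b\xi}\int\rho\,(\Gamma_\xi*\rho)\,dx\,d\xi .$$

Consider case (i). The range $\xi\ge1$ contributes at most $CM^2$. For $\xi\le1$, covering $\mathbb R^D$ by cubes of side $\sqrt\xi$ gives $\|\Gamma_\xi*\rho\|_{L^\infty}\le C\xi^{-(D-s)/2}$.

Choose $p\in[1,2]$ with $p>2-\frac2{D-s}$, taking $p<\gamma$ if $\gamma>1$ and $p=1$ if $\gamma=1$. By the Hölder and Young inequalities,

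$$\int\rho\,(\Gamma_\xi*\rho)\,dx\le\|\Gamma_\xi*\rho\|_{L^\infty}^{2-p}\|\rho\|_{L^p}^p\le C\xi^{-(D-s)(2-p)/2}\|\rho\|_{L^p}^p .$$

The power of $\xi$ is integrable at zero. Hence $W\le C+C\|\rho\|_{L^p}^p$.

If $\gamma>1$, interpolation with the mass absorbs the last term, so $\|\rho\|_{L^\gamma}$ is bounded. If $\gamma=1$, then $\int\rho\log\rho\le C$. The bound on the second moment then gives $\int\rho|\log\rho|\le C$.

In case (ii), the Hardy–Littlewood–Sobolev inequality and interpolation give $W\le CM^{2/3}\int\rho^{4/3}$. This is absorbed when $M$ is small.

In every case, the resulting bound implies uniform integrability. ∎

## References

1. A. Gamba et al., Percolation, morphogenesis, and Burgers dynamics in blood vessels formation, *Phys. Rev. Lett.* 90 (2003), 118101.
2. F. Filbet, P. Laurençot, B. Perthame, Derivation of hyperbolic models for chemosensitive movement, *J. Math. Biol.* 50 (2005), 189–207.
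3. F. Filbet, C.-W. Shu, Approximation of hyperbolic models for chemosensitive movement, *SIAM J. Sci. Comput.* 27 (2005), 850–872.
4. C. Di Russo, A. Sepe, Existence and asymptotic behavior of solutions to a quasilinear hyperbolic-parabolic model of vasculogenesis, arXiv:1112.1940.
5. T. Crin-Barat, Q. He, L.-Y. Shou, The hyperbolic-parabolic chemotaxis system for vasculogenesis: global dynamics and relaxation limit toward a Keller–Segel model, arXiv:2201.06512.
6. W. Lee, Shock-type singularity of the hyperbolic-parabolic chemotaxis system, arXiv:2501.09656.
7. L. Chen, F. Huang, L. Liu, Weak entropy solution for a Keller–Segel type fluid model, arXiv:2108.04721.
8. P. Goldreich, S. Weber, Homologously collapsing stellar cores, *Astrophys. J.* 238 (1980).
9. G. Chen, Z. Lin, Collapse of white dwarfs above the Chandrasekhar mass, arXiv:2609.34075.
10. Y. Deng, T.-P. Liu, T. Yang, Z. Yao, Solutions of Euler–Poisson equations for gaseous stars, *Arch. Ration. Mech. Anal.* 164 (2002).
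11. Y. Guo, M. Hadžić, J. Jang, Continued gravitational collapse for Newtonian stars, *Arch. Ration. Mech. Anal.* 239 (2021); arXiv:1811.01616.
12. Y. Guo, M. Hadžić, J. Jang, Larson–Penston self-similar gravitational collapse, *Comm. Math. Phys.* 386 (2021).
13. Y. Guo, M. Hadžić, J. Jang, M. Schrecker, Gravitational collapse for polytropic gaseous stars: self-similar solutions, *Arch. Ration. Mech. Anal.* 246 (2022).
14. Y. Guo, M. Hadžić, J. Jang, M. Schrecker, Nonlinear stability of the Larson–Penston collapse, arXiv:2509.12435.
15. F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, II, *Ann. of Math.* 196 (2022).
16. F. Hoyle, On the fragmentation of gas clouds into galaxies and stars, *Astrophys. J.* 118 (1953).
17. A. Einstein, E. G. Straus, The influence of the expansion of space on the gravitation fields surrounding the individual stars, *Rev. Mod. Phys.* 17 (1945).
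18. R. C. Tolman, Effect of inhomogeneity on cosmological models, *Proc. Natl. Acad. Sci. USA* 20 (1934).
19. F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schrödinger equation with critical nonlinearity, *Comm. Math. Phys.* 129 (1990).
20. T. Makino, On a local existence theorem for the evolution equation of gaseous stars, in *Patterns and Waves*, North-Holland, 1986.
21. A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.
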